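\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\T{{\mathcal T}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\pa{\partial}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Tanner's law as the small slippage limit\\ of the thin film equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one dimensional thin film equation with complete wetting, for any slip exponent $n\in(0,3)$, as the slip length tends to zero. We prove that on the logarithmic time scale its solutions converge to the unique solution of the quasi-static model: parabolic drops spread according to Tanner's law $V=\theta^3/3$ and merge when they meet. The initial datum may be any non-negative $H^1$ function whose positivity set has a boundary of measure zero, and an example shows that the statement is false without this condition. Delgadino and Mellet had obtained the law as an integrated inequality, and as an equality for a single drop under an unproved compactness hypothesis. The main new tool is a nonlocal entropy, which compares the squared height of the film with the mass lying between the point and a reference particle.
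\end{abstract}

\section{Introduction}

\paragraph{The thin film equation with small slippage.}
In the lubrication regime, the height of a viscous drop driven by surface tension solves a degenerate fourth order equation. Without slip at the substrate, a moving contact line dissipates an infinite amount of energy \cite{HS}. With a slip length $\eps\ll1$, it moves at a speed of order $1/|\ln\eps|$ \cite{GO,Glasner}. On the time scale of this motion the equation reads
\begin{equation}\label{eq:tfe}
\pa_tu+L\,\pa_x\big(m(u)u_{xxx}\big)=0,\qquad m(s)=s^3+\eps^{3-n}s^n,\qquad L=|\ln\eps|,
\end{equation}
where $n\in(0,3)$ is fixed. We consider it on a bounded interval $\Omega$, with $u_x=m(u)u_{xxx}=0$ on $\pa\Omega$ and with an initial datum $u_{in}\in H^1(\Omega)$, $u_{in}\ge0$, $u_{in}\not\equiv0$. By scaling we take $\Omega=(0,1)$, and by even reflection we work on the circle $\TT=\RR/2\mathbb Z$. We write
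$$\Sigma_0=\{u_{in}>0\}\subset\TT,\qquad \TT_T=(0,T)\times\TT .$$

\paragraph{Previous results.}
According to Tanner \cite{Tanner}, the speed of the edge of a drop is proportional to the cube of the apparent contact angle. Giacomelli and Otto \cite{GO} proved the resulting spreading rate for $|\{u>\eps\}|$ up to multiplicative constants. The law was proved for travelling waves by Giacomelli, Gnann and Otto \cite{GGO}, and its partial wetting analogue by Gnann and Wisse \cite{GW}. Other vanishing slip regimes are studied by formal asymptotics in \cite{KV}.

The closest work is that of Delgadino and Mellet \cite{DM}, whose framework we adopt. For general data they show that, along subsequences, the wetted region expands, the profiles become unions of parabolas, and the total wetted length grows \emph{at least} as fast as Tanner's law predicts \cite[Theorem 1.11]{DM}. They obtain the law itself \cite[Theorem 1.13]{DM} if the limit $w$ of the solutions $u^\eps$ is assumed to be a single drop and to satisfy
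\begin{equation}\label{eq:hyp}
\lim_{\eps\to0}\int_0^T\!\!\int u^\eps(u^\eps_{xx})^2\,dx\,dt=\int_0^T\!\!\int_{\{w>0\}}w\,w_{xx}^2\,dx\,dt .
\end{equation}
They also leave open whether separate drops can exchange mass \cite[Remark 1.15]{DM}. We know of no later work settling these questions. Here we prove \eqref{eq:hyp}, exclude the exchange of mass, and identify the limit for all times, through mergers and collisions with $\pa\Omega$.

\paragraph{The quasi-static model with merging drops.}
Let $\Sigma\ne\TT$ be an open set containing $\Sigma_0$. We call its components \emph{drops}, and their endpoints \emph{contact points}. A drop $K$ has mass $M_K=\int_Ku_{in}$ and contact angle $\theta_K=6M_K/|K|^2$. We set
\begin{equation}\label{eq:W}
W_\Sigma=\sum_{K=(a,b)}\theta_K\frac{(x-a)(b-x)}{b-a}\one_K,\qquad
\tau_\Sigma=\frac13\sum_{K=(a,b)}\theta_K^3(\delta_a+\delta_b).
\end{equation}
Thus $W_\Sigma$ is the parabola of mass $M_K$ on each drop. If $\Sigma=\TT$, we let $W_\Sigma$ be the mean of $u_{in}$ and $\tau_\Sigma=0$. If $(a,b)$ is an interval with $a,b\notin\Sigma$, then $6\int_a^bu_{in}=\sum_{K\subset(a,b)}\theta_K|K|^2\le(b-a)^2\sup_{K\subset(a,b)}\theta_K$, and so
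\begin{equation}\label{eq:merge}
\sum_{K\subset(a,b)}\theta_K^3\ge\Big(\frac6{(b-a)^2}\int_a^bu_{in}\,dx\Big)^3 .
\end{equation}

\begin{definition}
A \emph{Tanner flow} starting from $u_{in}$ is a non-decreasing family of open sets $\Sigma(t)\supset\Sigma_0$, $t>0$, all of whose drops have positive mass, such that
\begin{equation}\label{eq:tanner}
\one_{\Sigma(t)}\,dx=\one_{\Sigma_0}\,dx+\int_0^t\tau_{\Sigma(s)}\,ds\qquad\mbox{as measures on $\TT$, for all $t>0$.}
\end{equation}
Its profile is $w(t)=W_{\Sigma(t)}$.
\end{definition}

Equation \eqref{eq:tanner} is the weak form of the law $V=\frac13|w_x|^3$ used in \cite{DM}; see \cite{GlK,GrK} for other notions of solution of quasi-static models. With finitely many drops there is an explicit solution. Each drop keeps its center, its length $\ell$ obeys $\frac d{dt}\ell^7=1008M^3$, and drops that touch are replaced by a single one. A drop that reaches $\pa\Omega$ merges with its mirror image.

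\paragraph{The apparent support.}
As in \cite{DM}, the wetted region is measured by
$$\rho^\eps=B^\eps(u^\eps),\qquad B^\eps(0)=0,\qquad {B^\eps}'(s)=\frac1L\int_s^\infty\frac{\xi\,d\xi}{m(\xi)} .$$
Rescaling $s$ by $\eps$ and using $n<3$, one finds, uniformly in $s>0$,
\begin{equation}\label{eq:B}
LB^\eps(s)=\ln(1+s/\eps)+O(1),\qquad L^2{B^\eps}'(s)^2m(s)\le C(s+\eps).
\end{equation}

\paragraph{Main results.}
Throughout, $u^\eps$ is any solution of \eqref{eq:tfe} in the usual zero contact angle class, which is recalled in Section \ref{sec:apriori}. First, the limit problem has at most one solution, even with infinitely many drops.

\begin{proposition}\label{prop:unique}
Two Tanner flows starting from $u_{in}$ agree up to a null set for every $t>0$, and their profiles agree for almost every $t>0$.
\end{proposition}

The next theorem holds for all initial data. It shows that drops do not exchange mass, and that Tanner's law can fail only on $\pa\Sigma_0$.

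\begin{theorem}\label{thm:general}
Every sequence $\eps\to0$ has a subsequence along which the following hold.
\begin{itemize}
\item[(i)] For all $t\ge0$, $\rho^\eps(t)$ converges weakly-$*$ in $L^\infty(\TT)$ to a function $\rho(t)$ with values in $[0,1]$. It is non-decreasing in $t$, and $\rho(0)=\one_{\Sigma_0}$.
\item[(ii)] Let $\Sigma(t)$ be the largest open set on which $\rho(t)=1$ a.e., and let $w(t)=W_{\Sigma(t)}$. Then $u^\eps(t)\to w(t)$ uniformly for a.e.\ $t>0$.
\item[(iii)] We have $u^\eps\to w$ in $L^p(0,T;H^1(\TT))$ for all $p,T<\infty$, and for all $t>0$
\begin{equation}\label{eq:defect}
\rho(t)\,dx=\one_{\Sigma_0}\,dx+\int_0^t\tau_{\Sigma(s)}\,ds+\nu_t,\qquad 0\le\nu_t\le\one_{\pa\Sigma_0}\,dx .
\end{equation}
\end{itemize}
\end{theorem}

This leads to our main result.

\begin{theorem}[Tanner's law]\label{thm:main}
Let $n\in(0,3)$ and $|\pa\Sigma_0|=0$. Then there is a unique Tanner flow $\Sigma(t)$ starting from $u_{in}$. If $w$ is its profile, then for all $p,T<\infty$ the whole family satisfies, as $\eps\to0$,
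\begin{align*}
u^\eps&\to w&&\mbox{in }L^p(0,T;H^1(\TT)),\\
\rho^\eps&\to\one_{\Sigma(t)}&&\mbox{in }C([0,T];L^1(\TT)),\\
u^\eps(u^\eps_{xx})^2&\to w\,w_{xx}^2\one_{\{w>0\}}&&\mbox{in }L^1(\TT_T).
\end{align*}
\end{theorem}

In particular we obtain the exact limit of the quantity estimated in \cite{GO}.

\begin{corollary}\label{cor:support}
If $|\pa\Sigma_0|=0$, then $|\{u^\eps(t)>\eps^\alpha\}\,\triangle\,\Sigma(t)|\to0$ for all $t>0$ and $\alpha\in(0,1]$. For example, if $\Sigma_0\cap\Omega$ is one interval of length $\ell_0$ and mass $M$, compactly contained in $\Omega$, then until the limit drop reaches $\pa\Omega$,
$$\lim_{\eps\to0}|\{x\in\Omega:u^\eps(t,x)>\eps\}|=(\ell_0^7+1008M^3t)^{1/7}.$$
\end{corollary}

The condition on $\pa\Sigma_0$ cannot be removed.

\begin{proposition}\label{prop:example}
There are Lipschitz data, with $|\Sigma_0|$ arbitrarily small, for which $\rho^\eps(t)\to1$ in $L^1(\TT)$ for every $t>0$ and $u^\eps$ converges to a constant. For these data, $\tau_{\Sigma(t)}=0$ and $\nu_t=\one_{\pa\Sigma_0}dx\ne0$ for all $t>0$.
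\end{proposition}

In this example the defect is a jump at $t=0$. We do not know whether $\nu_t$ can also grow at positive times when $|\pa\Sigma_0|>0$.

\paragraph{The formal argument.}
A parabolic drop with angle $\theta$ has $\int uu_{xx}^2=\frac23\theta^3$, whatever its size. So \eqref{eq:hyp} could fail because of microscopic drops running ahead of the contact line. To detect them, suppose that the substrate is dry to the left and let $Z$ be the mass to the left of $x$. Set
$$p=u_x,\qquad r=uu_{xx},\qquad q=u^2/Z,\qquad\sigma=uq_x=q(2p-q).$$
For $m(u)=u^3$, and ignoring boundary terms, one computes
$$\frac d{dt}\,\frac1{2L}\int\ln\frac Z{u^2}\,dx=-\int\frac1u\Big(r^2-\frac34r\sigma+\frac14\sigma^2\Big)dx .$$
The quadratic form is positive definite, so the right hand side controls $\int uu_{xx}^2$. In the wedge behind a contact line, $Z$ is comparable to $u^2$. Hence, at leading order, the functional only measures the thin regions that lie \emph{behind} some fluid. Once truncated, it is non-negative and initially zero on a dry interval, so it leaves no dissipation for microscopic drops. Section \ref{sec:entropy} makes this rigorous.

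\paragraph{Organization of the paper.}
Section \ref{sec:apriori} contains the a priori estimates. Section \ref{sec:rho} proves parts (i) and (ii) of Theorem \ref{thm:general}, and Section \ref{sec:entropy} proves the nonlocal entropy inequality. Section \ref{sec:general} completes the proof of Theorem \ref{thm:general} and gives the example. Uniqueness is proved in Section \ref{sec:unique}, and Theorem \ref{thm:main} and its corollary in Section \ref{sec:main}. Appendix \ref{app} justifies two local identities.

\section{Solutions and a priori estimates}\label{sec:apriori}

We take $\eps$ small and often write $u$ for $u^\eps$. Constants $C$ may depend on $n$, $u_{in}$, $T$ and test functions, but not on $\eps$, $\delta$ or $t\le T$. Expressions containing $u_{xx}$, $u_{xxx}$ or $1/u$ are set to zero on $\{u=0\}$. We fix a smooth non-decreasing function $\eta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let
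$$J=Lm(u)u_{xxx},\qquad D(t)=L\int_\TT m(u)u_{xxx}^2\,dx .$$
By a \emph{solution} we mean a continuous function $u\ge0$ on $[0,\infty)\times\TT$, even in $x$, with $u(0)=u_{in}$, such that for all $T>0$:
\begin{itemize}
\item[(S1)] $u$ is a classical solution in $\{u>0,\,t>0\}$, and $\pa_tu+\pa_xJ=0$ in $\mathcal D'(\TT_T)$;
\item[(S2)] $\frac12\int u_x(T)^2dx+\int_0^TD\,dt\le\frac12\int(u_{in}')^2dx$;
\item[(S3)] $u(t)\in C^1(\TT)$ for a.e.\ $t$, and $u_x^4/u\in L^1(\TT_T)$; if $n<1$, also $u\in L^2(0,T;H^2(\TT))$.
\end{itemize}
No uniformity in $\eps$ is required in (S3). The classical constructions \cite{BF,BBD,BP} provide such solutions, and these include the ones used in \cite{DM} (see Proposition 2.1, Remark 2.2 and the beginning of Section 3 there, together with \eqref{eq:H2} below).

\paragraph{Consequences of the energy inequality.}
By (S2) and conservation of mass, $u(t)$ is bounded in $H^1(\TT)\subset C^{1/2}(\TT)$, and $\int_0^\infty D\,dt\le C$. If $u\ge h>0$ on an interval $I$, then
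\begin{equation}\label{eq:osc}
\int_I|u_{xxx}|\,dx\le\Big(\frac{|I|\,D}{Lh^3}\Big)^{1/2}.
\end{equation}
Around a point where $u\ge\delta$ we have $u\ge\delta/2$ on an interval of length $c\delta^2$. Therefore
\begin{equation}\label{eq:bulk}
|u_x|+|u_{xx}|\le C_\delta\big(1+\sqrt{D/L}\big)\qquad\mbox{on }\{u\ge\delta\}.
\end{equation}
We use the Lipschitz estimate \cite[Lemma 3.1]{DM}. It states that a non-negative $v\in C^1(\overline\Omega)$ with $v'=0$ on $\pa\Omega$ satisfies $\|v'\|_\infty^4\le C(1+L\int_{\{v>0\}}m(v)(v''')^2)$, where $C$ depends only on $n$ and a bound for $\|v\|_\infty$. Thus, for a.e.\ $t$,
\begin{equation}\label{eq:lip}
P(t):=1+\|u_x(t)\|_\infty\le C(1+D(t))^{1/4}.
\end{equation}

\paragraph{Entropy identities.}
Let
$$\mu=\mu[u]=uu_{xx}^2,\qquad A=A[u]=\tfrac13u_x^3-uu_xu_{xx},\qquad \T^\eps(\phi)=\int(\phi\mu-\phi'A)\,dx .$$
On $\{u>0\}$ we have $\mu+\pa_xA=-uu_xu_{xxx}$. The following lemma is proved in Appendix \ref{app}.

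\begin{lemma}\label{lem:identity}
Let $\psi:[0,\infty)\to[0,1]$ be smooth and equal to $1$ near $0$. Define $\Psi(0)=0$ and $\Psi'(s)=\frac1L\int_s^\infty\psi(\xi)\xi/m(\xi)\,d\xi$. Then $\int_{\TT_T}\mu\le C$, and in $\mathcal D'(\TT_T)$
\begin{equation}\label{eq:Psi}
\pa_t\Psi(u)=\psi(u)\mu-\psi'(u)u_xA+\pa_x\big(\psi(u)A-\Psi'(u)J\big).
\end{equation}
\end{lemma}

For $\psi=1$ this is the equation for $\rho^\eps$ found in \cite{DM}. By \eqref{eq:B} it gives, for smooth $\phi$,
\begin{equation}\label{eq:rho}
\frac d{dt}\int\phi\rho^\eps\,dx=\T^\eps(\phi)+O\big(\sqrt{D/L}\big).
\end{equation}

To localize at small heights we use the weight
$$\omega_\delta(s)=\min\{1,(\delta/s)^\beta\},\qquad\beta=\tfrac1{24}.$$

\begin{lemma}\label{lem:flux}
For $\vphi\in C^1(\TT)$, $\delta>0$ and a.e.\ $t$,
$$\int\vphi^2\omega_\delta(u)\big(|u_x|^3+|uu_xu_{xx}|\big)dx\le C\delta^\beta\Big(1+\int\vphi^4\mu\,dx\Big)^{1/2}.$$
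\end{lemma}

\begin{proof}
We have $\sqrt u\,\omega_\delta(u)\le C\delta^\beta$. The bound on the second term thus follows from the Cauchy--Schwarz inequality and the $H^1$ bound. Let $X(s)=\int_0^s\omega_\delta\le2s\omega_\delta(s)$. Integrating by parts on each component of $\{u>0\}$, we get
$$\int\vphi^2\omega_\delta(u)|u_x|^3=-2\int\vphi^2X(u)|u_x|u_{xx}-\int(\vphi^2)'X(u)|u_x|u_x .$$
The first integral on the right has just been estimated, and the last is at most $C\delta^\beta$ in absolute value.
\end{proof}

Taking for $\delta$ a uniform upper bound of $u$ gives the same estimate without the weight and without $\delta^\beta$.

\section{The limits of $\rho^\eps$ and $u^\eps$}\label{sec:rho}

This section proves parts (i) and (ii) of Theorem \ref{thm:general}. By \eqref{eq:B} we have $0\le\rho^\eps\le1+C/L$ and $\rho^\eps(0)\to\one_{\Sigma_0}$. By \eqref{eq:rho} and Lemmas \ref{lem:identity} and \ref{lem:flux}, the function $t\mapsto\int\phi\rho^\eps$ is bounded in $BV(0,T)$ for each smooth $\phi$. Helly's theorem and a diagonal argument give a subsequence along which $\rho^\eps(t)$ converges weakly-$*$ to some $\rho(t)$ for every $t\ge0$. We may also assume that $D(t)/L\to0$ for a.e.\ $t$. We define $\Sigma(t)$ as in the theorem.

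\subsection{Monotonicity and the mass of each drop}

The monotonicity of $\rho$ is due to \cite{DM}. We prove a version of it at small spatial scales, which also prevents mass from crossing the complement of $\Sigma(t)$.

\begin{proposition}\label{prop:mass}
The function $\rho$ is non-decreasing in $t$. Moreover, for all $t>0$,
$$Y^\eps(x):=\int_0^x\big(u^\eps(t,x')-u_{in}(x')\big)dx'\to0\qquad\mbox{for every }x\notin\Sigma(t).$$
\end{proposition}

\begin{proof}
Let $\delta=\exp(-\sqrt L)$, and apply Lemma \ref{lem:identity} with $\psi(s)=\eta(\ln s/\ln\delta)$. Then $\psi=1$ on $[0,\delta^2]$, $\psi=0$ on $[\delta,\infty)$, and $0\le-s\psi'\le CL^{-1/2}$. The function $\Psi$ is non-decreasing and equals a constant $\Psi_\infty$ on $[\delta,\infty)$. Since $0\le(B^\eps-\Psi)'(s)\le1/(L\max\{s,\delta^2\})$, we have $|\rho^\eps-\Psi(u)|\le CL^{-1/2}$ and $\Psi_\infty\to1$.

Completing the square gives $u_xA\ge-\frac34u\mu$. Hence \eqref{eq:Psi} implies
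$$\pa_t\Psi(u)\ge-CL^{-1/2}\mu+\pa_x\big(\psi(u)A-\Psi'(u)J\big).$$
The flux is supported in $\{u\le\delta\}$. By Lemma \ref{lem:flux} and \eqref{eq:B}, its norm in $L^1(\TT_T)$ is at most $C\delta^\beta$. Let $\bar\rho^\eps$ be the convolution of $\Psi(u)$ in $x$ with a standard mollifier of radius $L^{-3}$. Then $\bar\rho^\eps(t)$ converges weakly-$*$ to $\rho(t)$, and
\begin{equation}\label{eq:small}
\int_{\TT_T}(\pa_t\bar\rho^\eps)_-\,dx\,dt\le CL^{-1/2}+CL^3\delta^\beta\to0 .
\end{equation}
This proves that $\rho$ is non-decreasing.

Fix $t$ and let $S=\{x:\max_{s\le t}u(s,x)\ge1/L\}$. If $u(s,x)\ge1/L$, the H\"older bound gives $u(s)\ge\delta$ within distance $L^{-3}$ of $x$, and so $\bar\rho^\eps(s,x)=\Psi_\infty$. Therefore \eqref{eq:small} yields $\int_S(\Psi_\infty-\bar\rho^\eps(t))\,dx\to0$, and the integrand is non-negative. On the other hand $Y^\eps=-\int_0^tJ\,ds$, because $J$ is odd. Thus
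$$\int_{\TT\setminus S}|Y^\eps|\,dx\le\int_0^t\!\!\int_{\{u<1/L\}}|J|\le C\big(Lm(1/L)\big)^{1/2}\to0 .$$
Together these show that $\int_\TT|Y^\eps|(\Psi_\infty-\bar\rho^\eps(t))\,dx\to0$. The functions $Y^\eps$ are bounded and equi-Lipschitz, and any uniform limit point $Y$ satisfies $\int|Y|(1-\rho(t))=0$. So the open set $\{Y\neq0\}$ is contained in $\Sigma(t)$.
\end{proof}

\subsection{Identification of the profile}

The rest of this section follows \cite[Sections 4 and 5]{DM}, with Proposition \ref{prop:mass} supplying the masses. Let $v\ge0$ be continuous, with $v'''=0$ on $\{v>0\}$. Define $\tau[v]$ as in \eqref{eq:W}, using the components of $\{v>0\}$ and the slopes $\theta>0$ of $v$ at their ends. On such a component $(a,b)$ we have $\mu[v]=-\pa_xA[v]$, and therefore
\begin{equation}\label{eq:parabola}
\int_a^b\big(\phi\mu[v]-\phi'A[v]\big)dx=\tfrac13\theta^3\big(\phi(a)+\phi(b)\big).
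\end{equation}

\begin{lemma}\label{lem:lsc}
Let $\vphi$ be smooth. For a.e.\ $t$ we have $\T^\eps(\vphi^4)\ge-C$. Moreover, if $u^\eps(t)\to v$ uniformly along a further subsequence, then $v'''=0$ on $\{v>0\}$, the convergence holds in $C^2_{loc}(\{v>0\})$, and $\liminf\T^\eps(\vphi^4)\ge\int\vphi^4\,d\tau[v]$ along that subsequence.
\end{lemma}

\begin{proof}
Lemma \ref{lem:flux} gives $\T^\eps(\vphi^4)\ge\frac12\int\vphi^4\mu-C$. The statements on $\{v>0\}$ follow from \eqref{eq:osc} and $D(t)/L\to0$. For the last claim we may assume that $\int\vphi^4\mu$ is bounded. By Lemma \ref{lem:flux}, the integral of $|(\vphi^4)'A|$ over $\{u<\delta\}$ is then $O(\delta^\beta)$. Hence $(\vphi^4)'A[u^\eps]\to(\vphi^4)'A[v]$ in $L^1(\TT)$. We apply Fatou's lemma to $\vphi^4\mu$ and sum \eqref{eq:parabola} over the components.
\end{proof}

For each open interval $I$ with rational endpoints, choose a smooth $\vphi_I$ which is positive on $I$ and zero elsewhere, and let $t_I=\inf\{t:I\subset\Sigma(t)\}$. If $t_I<s<T$, then $\rho(s)=\rho(T)=1$ on $I$, so \eqref{eq:rho} gives $\int_s^T\T^\eps(\vphi_I^4)\,dt\to0$. The negative part of $\T^\eps(\vphi_I^4)$ tends to zero in $L^1(0,T)$, by Lemma \ref{lem:lsc} and dominated convergence. Hence $\T^\eps(\vphi_I^4)\to0$ in $L^1(s,T)$. After a diagonal extraction, for a.e.\ $t$ we have $\T^\eps(\vphi_I^4)\to0$ for all $I$ with $t_I<t$. If $t$ is not one of the countably many $t_I$, these intervals cover $\Sigma(t)$.

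Fix such a $t$, and let $v$ be a uniform limit point of $u^\eps(t)$. By \eqref{eq:B} we have $\{v>0\}\subset\Sigma(t)$. By Lemma \ref{lem:lsc}, no component of $\{v>0\}$ has an endpoint in $\Sigma(t)$. If $\Sigma(t)=\TT$, then $v$ is positive, hence constant. Otherwise, on each drop of $\Sigma(t)$ the function $v$ is a parabola, possibly zero, which vanishes at both ends. Its mass is that of $u_{in}$ on the drop, by Proposition \ref{prop:mass}. In both cases $v=W_{\Sigma(t)}$. This proves (i) and (ii).

\section{A nonlocal entropy}\label{sec:entropy}

A \emph{gap} is a component of $\TT\setminus\overline{\Sigma_0}$. We fix a gap $I$ and a time $T$. In this section $u$ is viewed as a periodic function on $\RR$, and $I$ as an interval of $\RR$.

\subsection{The mass variable}

If $n\ge1$ we set $\Phi(s)=s$ and $c_\eps=0$. If $n<1$, films thinner than $\eps$ are very mobile, and we discount their mass by using the Bernis--Friedman entropy \cite{BF}:
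$$\Phi(0)=\Phi'(0)=0,\qquad\Phi''=\frac{c_\eps}m,\qquad c_\eps=\Big(\int_0^\infty\frac{ds}{m(s)}\Big)^{-1}\le C\eps^2 .$$
In both cases, with $\kappa=\min\{1,3-n\}$,
\begin{equation}\label{eq:Phi}
\begin{gathered}
0\le s-\Phi(s)\le C\eps,\qquad s^2\le C(s+\eps)\Phi(s),\\
\frac{(\Phi'(s)m(s)-s^3)^2}{m(s)}\le C\eps^{2\kappa}(s+\eps)^{2-2\kappa}\Phi(s).
\end{gathered}
\end{equation}
By scaling it suffices to check this for $\eps=1$. It is then immediate for $n\ge1$. For $n<1$ it follows from $\Phi'(s)\sim cs^{1-n}$ at $0$ and $1-\Phi'(s)=O(s^{-2})$ at infinity. We also have (see Appendix \ref{app})
\begin{equation}\label{eq:Phieq}
\pa_t\Phi(u)+\pa_x\tilde J=-e,\qquad\tilde J=\Phi'(u)J-c_\eps Lu_xu_{xx},\qquad e=c_\eps Lu_{xx}^2\ge0 .
\end{equation}
Conservation of mass and \eqref{eq:Phi} give $\int_{\TT_T}e\le C\eps$.

We define
$$Z(t,x)=\int_0^x\Phi(u(t,x'))\,dx'-z(t),$$
where $z(0)$ is chosen so that $Z(0,\cdot)=0$ on $I$. For $n\ge1$ we keep $z$ constant, so that $Z$ is the mass counted from a fixed fluid particle.

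For $n<1$ we take a partition $(t_j)$ of $[0,T]$. Successively, we choose a zero $y_j$ of $Z(t_j,\cdot)$ and let $\dot z=-\int_0^{y_j}e\,dx$ on $(t_j,t_{j+1})$. Since $\tilde J$ is odd,
\begin{equation}\label{eq:Zt}
\pa_tZ=-\tilde J-\int_{y_j}^xe\,dx'\qquad\mbox{for }t_j<t<t_{j+1}.
\end{equation}
Fix $x_0\in I$. By induction on $j$, we have $|y_j-x_0|\le2$ and $|z(t)-z(0)|\le C\eps$. Indeed, the first bound at earlier steps gives the second. The second gives $\pm Z(t,x_0\pm2)\ge\int_\Omega u_{in}-C\eps>0$, by \eqref{eq:Phi} and conservation of mass in $\Omega$. By uniform continuity of $u$ and integrability of $e$, we can take the partition so fine that $|Z(t,y_j)|\le\eps^2$ on $[t_j,t_{j+1}]$.

In both cases $Z$ is continuous, belongs to $W^{1,1}_{loc}$, and is bounded on $[0,T]\times I$ uniformly in $\eps$. Moreover
\begin{equation}\label{eq:Z}
\pa_xZ=\Phi(u)\ge0,\qquad \sgn(Z)\,(\pa_tZ+\tilde J)\le0\quad\mbox{on }\{|Z|>\eps^2\}.
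\end{equation}
For $n<1$ the last inequality follows from \eqref{eq:Zt}, because $x-y_j$ has the sign of $Z$ on that set.

\subsection{The entropy inequality}

Let $Q=\sqrt L$, $\eps_1=L\eps$ and $k(s)=\eps_1k_0(s/\eps_1)$. Here $k_0$ is smooth and non-decreasing, with $k_0=1$ on $[0,\frac12]$ and $k_0(s)=s$ for $s\ge2$. Let $F$ be smooth, even and non-decreasing on $[0,\infty)$, with $F=0$ on $[-\frac12,\frac12]$ and $F(\xi)=\ln|\xi|$ for $|\xi|\ge2$. We define
$$\gamma^\eps=\frac1{2L}F\Big(\frac{QZ}{k(u)^2}\Big),\qquad
\Lambda(Z,s)=\frac12F\Big(\frac{QZ}{k(s)^2}\Big)+\ln\frac{k(s)}{\eps_1}.$$
Then $\gamma^\eps\ge0$, and $\gamma^\eps(0)=0$ on $I$. By \eqref{eq:B},
\begin{equation}\label{eq:gamma}
\gamma^\eps=L^{-1}\Lambda(Z,u)-\rho^\eps+O(L^{-1}\ln L).
\end{equation}

\begin{proposition}\label{prop:key}
Let $\phi=\vphi^4$ with $\vphi\in C_c^\infty(I)$. For all $\delta\in(0,1)$ and $t\le T$,
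$$\int\phi\gamma^\eps(t)\,dx+\frac1{48}\int_0^t\!\!\int_{\{u<\delta\}}\phi\,uu_{xx}^2\,dx\,ds\le C\big(\delta^\beta+\delta^{-1/2}L^{-1/5}\big).$$
\end{proposition}

The proof rests on two estimates at fixed time. Given $t$, let $y$ be a zero of $Z(t,\cdot)$ and set
\begin{equation}\label{eq:q}
k_y=k(u(t,y)),\qquad\zeta=Qk_y^2,\qquad q=\sgn(x-y)\frac{u^2}{|Z|+\zeta}.
\end{equation}
These quantities are never differentiated in time. We do not assume that $u(t,y)$ is small, so the estimates remain valid after the gap has closed.

\begin{lemma}\label{lem:upper}
The function $t\mapsto\int\phi\Lambda(Z,u)\,dx$ is locally absolutely continuous on $(0,T]$, and for a.e.\ $t$,
$$\frac1L\frac d{dt}\int\phi\Lambda(Z,u)\,dx\le-\frac12\int\phi\,q\,uu_{xxx}\,dx+CL^{-1/5}(1+D).$$
\end{lemma}

\begin{lemma}\label{lem:lower}
For a.e.\ $t$ and all $\delta\in(0,1)$,
\begin{multline*}
\T^\eps(\phi)+\frac12\int\phi\,q\,uu_{xxx}\,dx\ge\frac1{48}\int\phi\,\omega_\delta(u)\mu\,dx\\
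-C\delta^\beta\Big(1+\int_\TT\mu\,dx\Big)-C(\delta L)^{-1/2}(1+D).
\end{multline*}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Subtract \eqref{eq:rho} from the inequality of Lemma \ref{lem:upper}, and apply Lemma \ref{lem:lower}. Then integrate in time, using \eqref{eq:gamma} and the bounds on $\int D\,dt$ and $\int_{\TT_T}\mu$.
\end{proof}

We turn to the two lemmas, writing $k$, $\Phi$, $m$ for $k(u)$, $\Phi(u)$, $m(u)$. By \eqref{eq:Phi} we have $u^3\le Ck^2\Phi$ and $m\le Ck^3$ everywhere, and $k\le C\Phi$ where $u\ge\eps_1/2$. Since $k'(s)=0$ for $s\le\eps_1/2$, it follows that $|\pa_x(k^2)|\le C_1P\,\pa_xZ$ for some constant $C_1$. Integrating from $y$, we get
\begin{equation}\label{eq:k}
|k^2-k_y^2|\le C_1P|Z|,\qquad\mbox{hence}\qquad k^2\le CP(|Z|+\zeta),\quad|q|\le CP .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
All integrals are over $\supp\vphi$, where $|Z|\le C$. We repeatedly use the substitution $dZ=\Phi\,dx$. Let
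$$E=\{x:Q|Z|\le2k^2\},\qquad z_*=\frac{\eps_1^2}{2Q}=\frac12L^{3/2}\eps^2 .$$
The derivative $\Lambda_Z$ has the sign of $Z$. It vanishes unless $Q|Z|\ge k^2/2$, which implies $|Z|\ge z_*>\eps^2$. Outside $E$ we have $\Lambda_Z=1/(2Z)$ and $\Lambda_s=0$. Also $\Lambda_s=0$ where $u\le\eps_1/2$. Direct differentiation gives
$$|\Lambda_Z|\le\frac C{|Z|},\quad|\Lambda_{ZZ}|\le\frac C{Z^2},\quad|\Lambda_{Zs}|\le\frac C{k|Z|},\quad|\Lambda_s|\le\frac Ck,\quad|\Lambda_{ss}|\le\frac C{k^2}.$$
Taking the supports into account, we deduce
\begin{equation}\label{eq:dLambda}
|\pa_x\Lambda_Z|\le CP\frac\Phi{Z^2}\one_{\{|Z|\ge z_*\}},\qquad|\pa_x\Lambda_s|\le C\frac{P+Q}{k^2}\one_{E\cap\{u\ge\eps_1/2\}}.
\end{equation}

The chain rule applies to $\Lambda(Z,u)$, since $Z\in W^{1,1}_{loc}$ and $\Lambda$ depends on $u$ only where $u\ge\eps_1/2$, a region in which $u$ is classical. By \eqref{eq:Z},
\begin{align*}
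\frac1L\frac d{dt}\int\phi\Lambda&\le\frac1L\int\big(-\phi\Lambda_Z\tilde J+J\,\pa_x(\phi\Lambda_s)\big)\\
&=-\int\phi\,m\,(\Phi'\Lambda_Z-\pa_x\Lambda_s)u_{xxx}+\int\phi'm\Lambda_su_{xxx}-\frac{c_\eps}2\int\pa_x(\phi\Lambda_Z)u_x^2 .
\end{align*}
The second term is at most $C\sqrt{D/L}$. By \eqref{eq:dLambda}, the third is at most $C\eps^2P^3/z_*\le CL^{-3/2}P^3$. In the first term we write $m(\Phi'\Lambda_Z-\pa_x\Lambda_s)=\frac12uq+\Theta_1+\Theta_2$, where
$$\Theta_1=(\Phi'm-u^3)\Lambda_Z,\qquad\Theta_2=u^3\Big(\Lambda_Z-\frac{\sgn(x-y)}{2(|Z|+\zeta)}\Big)-m\,\pa_x\Lambda_s .$$
By \eqref{eq:Phi}, and since $k^2\le2Q|Z|$ on the support of $\Lambda_Z$,
$$\int\frac{\Theta_1^2}m\le C\eps^{2\kappa}Q^{1-\kappa}\int_{z_*}^\infty\frac{dZ}{Z^{1+\kappa}}\le CQ .$$
By \eqref{eq:k} and \eqref{eq:dLambda},
$$\frac{\Theta_2^2}m\le C(P+Q)^2\frac\Phi{k^2}\quad\mbox{on }E,\qquad
\frac{\Theta_2^2}m\le\frac{CQ\,\zeta^2\,\Phi}{|Z|(|Z|+\zeta)^2}\quad\mbox{outside }E .$$

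Suppose first that $C_1P\le Q/4$, so that $|k^2-k_y^2|\le Q|Z|/4$. On $E$ we then have $\frac23k_y^2\le k^2\le2k_y^2$ and $|Z|\le4k_y^2/Q$. Outside $E$ we have $|Z|\ge k_y^2/Q=\zeta/Q^2$. Hence $\int\Theta_2^2/m\le CQ\ln Q$.

Suppose next that $C_1P>Q/4$. We use $k^2\ge cQ(|Z|+z_*)$ on $E$, and $|Z|\ge z_*$ outside $E$. Since $|\ln z_*|\le CL$, we get
$$\int\frac{\Theta_2^2}m\le CL\Big(\frac{(P+Q)^2}Q+Q\Big)\le\frac{CP^2L}Q .$$

In both cases the Cauchy--Schwarz inequality gives
$$\Big|\int\phi(\Theta_1+\Theta_2)u_{xxx}\Big|\le C\sqrt{D/L}\,\Big(Q\ln Q+\frac{P^2L}Q\Big)^{1/2}\le CL^{-1/5}P\sqrt D .$$
We conclude with \eqref{eq:lip}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
Fix a time at which $u\in C^1$ and both $D$ and $\int_\TT\mu$ are finite. Let $p=u_x$, $r=uu_{xx}$ and $g=\phi\,\omega_\delta(u)$. The function $\phi-g$ is Lipschitz and supported in $\{u\ge\delta\}$. Its contribution to the left hand side of the lemma is therefore
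$$-\int(\phi-g)\Big(p-\frac q2\Big)uu_{xxx}=O\big(P\sqrt{D/(\delta L)}\big),$$
by \eqref{eq:k}. It remains to bound from below
$$\mathcal I=\T^\eps(g)+\frac12\int g\,q\,uu_{xxx}.$$

\emph{Step 1: an identity.} On $\{u>0\}\setminus\{y\}$ we have $up_x=r$, $ur_x=u^2u_{xxx}+pr$ and
$$uq_x=\sigma+f,\qquad\mbox{where}\quad\sigma=q(2p-q),\quad f=q^2(1-\Phi/u).$$
Note that $f=0$ if $n\ge1$. Let $H_1=\frac1{12}q^3-\frac14pq^2+\frac12rq$. Then
$$u\,\pa_xH_1=\Big(\frac r2-\frac\sigma4\Big)(\sigma+f)+\frac14r\sigma+\frac12qu^2u_{xxx}.$$
For fixed $\eps$ and $t$, the functions $q$, $\sigma$ and $f$ are $O(u^2)$. So every term above remains locally integrable after division by $u$. In particular, $H_1$ has a limit at each finite end of each component of $\{u>0\}\setminus\{y\}$. At a zero of $u$ this limit is $0$, because $H_1/u$ is integrable there and $1/u$ is not. Integrating by parts on each component, we obtain
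\begin{equation}\label{eq:I}
\mathcal I=\int\frac gu\Big(r^2-\frac34r\sigma+\frac14\sigma^2+\frac14f(\sigma-2r)\Big)-\int g_xH-g(y)[H_1]_y .
\end{equation}
Here $[H_1]_y$ is the jump of $H_1$ at $y$, taken to be $0$ if $u(y)=0$, and
$$H=A+H_1=\frac1{12}(2p-q)^2(p+q)-\frac12r(2p-q).$$

\emph{Step 2: the main terms.} Let $N=r^2+\sigma^2$. Since $(\frac34)^2<4\cdot\frac{11}{12}\cdot\frac16$, we have
$$r^2-\tfrac34r\sigma+\tfrac14\sigma^2\ge\tfrac1{12}N .$$
Next,
$$-g_xH=\beta\one_{\{u>\delta\}}\frac gu\,pH-\phi'\omega_\delta(u)H .$$
With $\lambda=p(2p-q)$ we find
$$pH=\tfrac1{12}\big(\lambda^2+\lambda(\sigma-6r)\big)\ge-\tfrac1{48}(\sigma-6r)^2\ge-N .$$
As $\beta=\frac1{24}$, the quadratic form and the term containing $pH$ together contribute at least $\frac1{24}\int gN/u$ to \eqref{eq:I}.

\emph{Step 3: the error terms.} From $q^2=2pq-\sigma$ we get $q^2\le4p^2+2|\sigma|$, and so $|H|\le C(|p|^3+N^{3/4})$. Since $|\phi'|\le C|\vphi|^3$, Young's inequality and Lemma \ref{lem:flux} give
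\begin{align*}
\int|\phi'|\omega_\delta(u)|H|&\le\frac1{96}\int\frac{gN}u+C\int_I\omega_\delta(u)\big(u^3+\vphi^2|p|^3\big)\\
&\le\frac1{96}\int\frac{gN}u+C\delta^\beta\Big(1+\int_\TT\mu\Big).
\end{align*}
The term containing $f$ is bounded by $\frac1{96}\int gN/u+C\int f^2/u$. By \eqref{eq:Phi} and \eqref{eq:k},
$$\int\frac{f^2}u=\int\frac{u^5(u-\Phi)^2}{(|Z|+\zeta)^4}\le C\eps^2P^2\int\frac{\Phi\,dx}{(|Z|+\zeta)^2}\le\frac{C\eps^2P^2}\zeta\le\frac{CP^2}{L^2}.$$

Finally, suppose that $h=u(y)>0$. Then $[H_1]_y=\frac16q_0^3+r(y)q_0$, where $q_0=h^2/\zeta\le C/Q$. On the interval of length $h/P$ centered at $y$ we have $u\ge h/2$, and $|u_{xx}|\le2P^2/h$ at some point. Hence \eqref{eq:osc} gives $|r(y)|\le C(P^2+\sqrt{D/L})$, and so $|[H_1]_y|\le CL^{-1/2}(1+D)$.

We collect these bounds and use \eqref{eq:lip} and $N/u\ge\mu$.
\end{proof}

\section{Proofs of Theorem \ref{thm:general} and Proposition \ref{prop:example}}\label{sec:general}

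\begin{proof}[Proof of Theorem \ref{thm:general} (iii)]
We keep the subsequence of Section \ref{sec:rho}. For a.e.\ $t$, $u^\eps(t)\to w(t)$ uniformly and in $C^2_{loc}(\{w(t)>0\})$. By Fatou's lemma, $\mu[w]$, $A[w]$ and $|w_x|^3$ are integrable on $\TT_T$.

Fix $\delta>0$. By \eqref{eq:bulk} and \eqref{eq:lip},
$$\eta(u/\delta)\big(\mu+|A|+|u_x|^3\big)\le C_\delta(1+D/L)+C(1+D)^{3/4},$$
and the right hand side is equi-integrable as $\eps\to0$. By Vitali's theorem, $\eta(u/\delta)\mu$ and $\eta(u/\delta)A$ converge in $L^1(\TT_T)$, and $\eta(u/\delta)u_x$ converges in $L^3(\TT_T)$, to the corresponding expressions in $w$. Lemma \ref{lem:flux} bounds the integral of $|A|+|u_x|^3$ over $\{u<2\delta\}$ by $C\delta^\beta$. Letting $\delta\to0$, we conclude that
\begin{equation}\label{eq:Aconv}
A[u^\eps]\to A[w]\quad\mbox{in }L^1(\TT_T),\qquad u^\eps_x\to w_x\quad\mbox{in }L^3(\TT_T).
\end{equation}
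Together with the energy bound, this gives the convergence in $L^p(0,T;H^1)$.

By \eqref{eq:rho} and \eqref{eq:Aconv}, $\int_0^t\!\int\phi\mu[u^\eps]$ has a limit for every smooth $\phi$. We can therefore define a non-negative measure $\nu_t$ by
\begin{equation}\label{eq:nu}
\begin{aligned}
\int\phi\,d\nu_t&=\lim_{\eps\to0}\int_0^t\!\!\int\phi\big(\mu[u^\eps]-\mu[w]\big)\\
&=\lim_{\delta\to0}\lim_{\eps\to0}\int_0^t\!\!\int\phi\big(1-\eta(u^\eps/\delta)\big)\mu[u^\eps].
\end{aligned}
\end{equation}
Passing to the limit in \eqref{eq:rho} and using \eqref{eq:parabola} gives the identity in \eqref{eq:defect}. Since $\rho\le1$ and $\tau\ge0$, it implies $\nu_t\le\one_{\TT\setminus\Sigma_0}dx$. By Proposition \ref{prop:key} and \eqref{eq:nu}, $\nu_t$ vanishes on every gap. Hence $\nu_t\le\one_{\pa\Sigma_0}dx$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $\Sigma_0$ be the union of the open intervals with center $i2^{-j}$ and radius $j^{-2}2^{-j}$, for $i\in\mathbb Z$ and $j\ge j_0$. This set is even and dense in $\TT$, and $|\Sigma_0|\le4\sum_{j\ge j_0}j^{-2}$ is small for large $j_0$. Let $u_{in}(x)=\operatorname{dist}(x,\TT\setminus\Sigma_0)$. An interval of length $\ell\in[2^{2-j},2^{3-j})$, with $j\ge j_0$, contains an interval of generation $j$. So every short interval of length $\ell$ has mass $M\ge c\ell^2|\ln\ell|^{-4}$.

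Take any limit given by Theorem \ref{thm:general}, and $t>0$. Suppose that the endpoints of such an interval $(a,b)$ lie outside $\Sigma(t)$. Then \eqref{eq:defect} and \eqref{eq:merge} give
$$\ell\ge\int_0^t\tau_{\Sigma(s)}([a,b])\,ds\ge144M^3\ell^{-6}t\ge ct|\ln\ell|^{-12}.$$
This is false for small $\ell$, so $\TT\setminus\Sigma(t)$ is finite. Hence $\rho(t)=1$ a.e., $\Sigma(t)=\TT$, and $w(t)$ is constant. Since this holds for every subsequential limit, the proposition follows.
\end{proof}

\section{Proof of Proposition \ref{prop:unique}}\label{sec:unique}

We show that the $L^1$ distance between two flows does not increase. Given a Tanner flow, let $\vartheta(x)=\inf\{t>0:x\in\Sigma(t)\}\in[0,\infty]$ be its arrival time. By \eqref{eq:tanner}, $|\Sigma(t)|$ is continuous and tends to $|\Sigma_0|$ as $t\to0$. So, up to null sets, $\Sigma(t)=\{\vartheta\le t\}$ and $\Sigma_0=\{\vartheta=0\}$. For every bounded Borel function $G$ we then have
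\begin{equation}\label{eq:arrival}
\int_0^\infty\!\!\int G(s,x)\,d\tau_{\Sigma(s)}(x)\,ds=\int_{\{0<\vartheta<\infty\}}G(\vartheta(x),x)\,dx .
\end{equation}
Indeed, for the indicator functions of the sets $(0,t]\times S$ this is \eqref{eq:tanner}.

Let $\Sigma$ and $\tilde\Sigma$ be two flows, and let $h>0$. Set $\Sigma_1(t)=\Sigma(t+h)$ and $\Sigma_2(t)=\tilde\Sigma(t)$. Their arrival times are $\vartheta_1=(\vartheta-h)_+$ and $\vartheta_2=\tilde\vartheta$, and both satisfy \eqref{eq:arrival}. The sets $\{0<\vartheta_1=\vartheta_2<\infty\}$ are disjoint for different $h$, so they are null for all but countably many $h$. Fix such an $h$, and write $i'=3-i$. For a.e.\ $x$,
$$|\one_{\{\vartheta_1\le t\}}-\one_{\{\vartheta_2\le t\}}|-|\one_{\{\vartheta_1=0\}}-\one_{\{\vartheta_2=0\}}|=\sum_{i=1,2}\one_{\{0<\vartheta_i\le t\}}\sgn(\vartheta_{i'}-\vartheta_i).$$
Integrating and using \eqref{eq:arrival}, we obtain
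\begin{equation}\label{eq:contraction}
|\Sigma_1(t)\triangle\Sigma_2(t)|-|\Sigma(h)\setminus\Sigma_0|=\int_0^t\sum_{i=1,2}\int\sgn(\vartheta_{i'}(x)-s)\,d\tau_{\Sigma_i(s)}(x)\,ds .
\end{equation}

Every contact point of $\Sigma_i(s)$ is an atom of $\tau_{\Sigma_i(s)}$. So \eqref{eq:arrival} shows that for a.e.\ $s$ both measures are finite, and every contact point $x$ of $\Sigma_i(s)$ satisfies $\vartheta_i(x)=s\ne\vartheta_{i'}(x)$. Fix such an $s$. Each drop $K$ of $\Sigma_i(s)$ contributes $\frac23\theta_K^3$, $0$ or $-\frac23\theta_K^3$ to the integrand in \eqref{eq:contraction}.

If its contribution is positive, then $\vartheta_{i'}>s$ at both ends of $K$. These two points are then neither in $\Sigma_{i'}(s)$ nor contact points of it. So each drop $K'$ of $\Sigma_{i'}(s)$ that meets $K$ has both ends inside $K$. At those ends $\vartheta_i\le s$ and $\vartheta_i\neq s$, so $K'$ contributes $-\frac23\theta_{K'}^3$. By \eqref{eq:merge}, $\sum_{K'\subset K}\theta_{K'}^3\ge\theta_K^3$. Different drops $K$ use different drops $K'$, and so the integrand in \eqref{eq:contraction} is non-positive.

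Letting $h\to0$ gives $|\Sigma(t)\triangle\tilde\Sigma(t)|=0$ for all $t$. By \eqref{eq:tanner}, $\tau_{\Sigma(t)}=\tau_{\tilde\Sigma(t)}$ for a.e.\ $t$, so the two sets have the same contact points at such times. Each component of one set meets a component of the other, and neither contains a contact point. Hence they coincide, and the profiles agree. \qed

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:support}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a subsequence as in Theorem \ref{thm:general}. Since $|\pa\Sigma_0|=0$, we have $\nu_t=0$ for all $t$. By \eqref{eq:nu} and the convergence of $\eta(u/\delta)\mu$, it follows that $\mu[u^\eps]\to\mu[w]$ in $L^1(\TT_T)$.

Let $(a,b)$ be an interval with $a,b\notin\Sigma(t)$ and $\int_a^bu_{in}=0$. Then $\tau_{\Sigma(s)}((a,b))=0$ for $s\le t$, and \eqref{eq:defect} gives $\rho(t)=0$ a.e.\ on $(a,b)$. This has two consequences. First, every drop of $\Sigma(t)$ has positive mass. Second, for each gap $I$ the set $I\setminus\Sigma(t)$ is an interval, possibly empty or a point, on which $\rho(t)=0$ a.e. The gaps cover almost all of $\TT\setminus\Sigma(t)$, so $\rho(t)=\one_{\Sigma(t)}$. Thus \eqref{eq:defect} reduces to \eqref{eq:tanner}, and $\Sigma(t)$ is a Tanner flow.

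The right hand side of \eqref{eq:rho} converges in $L^1(0,T)$. Hence $\int\phi(\rho^\eps-\rho)\,dx\to0$ uniformly in $t\le T$ for smooth $\phi$. By density, this also holds uniformly for $\phi$ in a compact subset of $L^1(\TT)$. By \eqref{eq:tanner}, $\{1-2\rho(t):0\le t\le T\}$ is such a set. Therefore
$$\int|\rho^\eps-\rho|\,dx\le\int(1-2\rho)(\rho^\eps-\rho)\,dx+\frac CL\to0\qquad\mbox{uniformly on }[0,T].$$
By Proposition \ref{prop:unique} the limits do not depend on the subsequence, so the whole family converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:support}]
For $\alpha<1$ we have $\{u^\eps>\eps^\alpha\}=\{\rho^\eps>B^\eps(\eps^\alpha)\}$ and $B^\eps(\eps^\alpha)\to1-\alpha\in(0,1)$. The claim then follows from the convergence of $\rho^\eps(t)$ in $L^1$.

For $\alpha=1$ it remains to show that $|\{u^\eps(t)>\eps\}\cap S|\to0$ whenever $I$ is a gap and $S$ is a compact interval in the interior of $I\setminus\Sigma(t)$. By Proposition \ref{prop:key}, Theorem \ref{thm:main} and \eqref{eq:gamma}, $\Lambda(Z,u)/L\to0$ in $L^1$ on a neighborhood of $S$. Wherever $|Z|\ge\eps^{3/2}$, we have $\Lambda\ge\frac12\ln(Q|Z|/\eps_1^2)-C\ge L/5$. Since $Z$ is monotone in $x$, it follows that $|Z|<\eps^{3/2}$ on $S$ for small $\eps$. By \eqref{eq:Phi},
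$$c\,\eps\,|\{u^\eps(t)>\eps\}\cap S|\le\int_S\Phi(u)\,dx\le2\eps^{3/2},$$
which proves the claim. The formula for one drop follows from uniqueness and $\dot\ell=\frac23(6M/\ell^2)^3$.
\end{proof}

\appendix
\section{The local entropy identities}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:identity}]
Let $\eta_h(s)=\eta(s/h)$, and define $\Psi_h$ as $\Psi$, with $\psi\eta_h$ in place of $\psi$. Then $\Psi_h$ is the sum of a linear function and a function vanishing near $0$. Identity \eqref{eq:Psi} for $\Psi_h$ therefore follows from (S1) and the relation $\Psi_h''(u)u_xJ=(\psi\eta_h)(u)(\mu+\pa_xA)$ on $\{u>0\}$. As $h\to0$, $\Psi_h\to\Psi$ locally uniformly. Also $|\Psi_h'(u)J|\le{B^\eps}'(u)|J|$, which is in $L^2(\TT_T)$ by \eqref{eq:B}.

First take $\psi=1$ and integrate over $\TT_T$. We have
$$\Big|\int_\TT\eta_h'(u)u_xA\Big|=\frac13\Big|\int_\TT\big(2\eta_h'(u)+u\eta_h''(u)\big)u_x^4\Big|\le C\int_{\{0<u<2h\}}\frac{u_x^4}u,$$
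which tends to zero in $L^1(0,T)$ by (S3). Monotone convergence gives
$$\int_{\TT_T}\mu=\int_\TT\big(\rho^\eps(T)-\rho^\eps(0)\big)\le C .$$
For general $\psi$, the bound $|u_xA|/u\le C(u_x^4/u+\mu)\in L^1(\TT_T)$ now lets us pass to the limit in every term by dominated convergence.
\end{proof}

\begin{proof}[Proof of \eqref{eq:Phieq}]
For $n\ge1$ this is (S1), so let $n<1$. For $0\le v\in H^2(\TT)$ and $h>0$ we have $\int v_x^4/(v+h)^2=3\int v_x^2v_{xx}/(v+h)$. Applying the Cauchy--Schwarz inequality and letting $h\to0$, we get
\begin{equation}\label{eq:H2}
\int_{\{v>0\}}\frac{v_x^4}{v^2}\le9\int v_{xx}^2 .
\end{equation}
Define $\Phi_h$ by $\Phi_h''=\eta_h\Phi''$ and $\Phi_h(0)=\Phi_h'(0)=0$. A classical computation in $\{u>0\}$ gives
$$\pa_t\Phi_h(u)+\pa_x\big(\Phi_h'(u)J-c_\eps L\eta_h(u)u_xu_{xx}\big)=-c_\eps L\big(\eta_h(u)u_{xx}^2+\eta_h'(u)u_x^2u_{xx}\big).$$
We have $|\eta_h'(u)u_x^2u_{xx}|\le C\one_{\{0<u<2h\}}|u_{xx}|u_x^2/u$, which tends to zero in $L^1(\TT_T)$ by (S3) and \eqref{eq:H2}. The other terms converge by dominated convergence.
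\end{proof}

\end{document}
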